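# Byrnes's problem and optimal Prouhet partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the least length of a polynomial with coefficients ±1 and a zero of order $m$ at $1$ is $\exp\big((1+o(1))\sqrt{\tfrac12 m\log m}\big)$. The previous upper bounds were exponential in $m$. More generally, for every fixed $r\ge2$ and every large multiple $N$ of $r$, we determine asymptotically how many power sums can be made equal by splitting $\{0,\dots,N-1\}$ into $r$ classes. The proof adapts the local decodability approach to the existence of designs.

## 1. Introduction

Write $[N]=\{0,\dots,N-1\}$. A partition $[N]=A_1\cup\dots\cup A_r$ has *order* $m$ if

$$\sum_{a\in A_1}a^j=\dots=\sum_{a\in A_r}a^j\qquad(0\le j<m).$$

Let $m_r(N)$ be the largest order of such a partition, and let $N_r(m)$ be the least $N$ with $m_r(N)\ge m$. For $r=2$, the number $m_2(N)$ is the largest multiplicity at $1$ of a *Littlewood polynomial* $\sum_{a<N}\pm x^a$. It is also the largest order of a spectral-null binary word of length $N$.

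### Previous results

Prouhet [12] showed in 1851 that $N_r(m)\le r^m$. Byrnes asked for $N_2(m)$, and in particular whether it equals $2^m$.

Boyd [5] showed that $N_2(6)=48$. He also proved $N_2(m)\ge e^{(1+o(1))\sqrt m}$ by evaluating at roots of unity. Further exact values were found by Boyd [6], by Berend and Golan [2], and by Buhler, Golan, Pratt and Wagon [7], who reached $N_2(10)=240$. Since $N_2$ is submultiplicative, this gives $N_2(m)=O(1.73^m)$. To my knowledge, no subexponential upper bound was known.

In terms of multiplicity, Prouhet's construction and Boyd's argument give

$$\log X\ll\max_{N\le X}m_2(N)\ll\frac{(\log X)^2}{\log\log X}.$$

Closing this gap has been an open problem; see [3], [4] and [10, §1].

Two finer questions have also been studied.

* At Prouhet's lengths, Stong proved $m_2(2^{51})\ge52$ (see [7]). Hence $m_2(2^k)\ge\frac{52}{51}k-O(1)$.
* Roth, Siegel and Vardy [13] showed that $m_2(N)\ge m$ forces $N$ to be divisible by the least power of $2$ exceeding $m$. Freiman and Litsyn [9] showed that this condition is sufficient when $N$ is large enough in terms of $m$.

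### New results

Throughout, $r\ge2$ is fixed, constants may depend on $r$, and logarithms are natural.

**Theorem 1.** *As $m,X\to\infty$,*

$$\log N_r(m)\sim\sqrt{\tfrac12\,m\log m},\qquad \max_{N\le X}m_r(N)\sim\frac{(\log X)^2}{\log\log X}.$$

This follows from a formula for each individual $N$. Let $\varphi$ be Euler's function, $\Lambda$ von Mangoldt's function, and $v_p$ the $p$-adic valuation. For $r\mid N$ define

$$D(N)=\min_{p\mid r,\ p\text{ prime}}\big(p^{\,v_p(N/r)+1}-1\big),\qquad \kappa(N)=\min_{q\nmid N,\ q\text{ a prime power}}\frac{\varphi(q)}{\Lambda(q)},$$

$$B(N)=\min\{D(N),\ \kappa(N)\log N\}.$$

**Theorem 2.** *There is a constant $C$ such that every sufficiently large multiple $N$ of $r$ satisfies*

$$\Big(1-C\,\frac{(\log\log N)^2}{\log N}\Big)B(N)\le m_r(N)\le B(N).$$

We also obtain sharp answers to the two finer questions.

**Theorem 3.**

(a) *Let $p$ be the least prime not dividing $r$. As $k\to\infty$,*
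$$m_r(r^k)=\frac{(p-1)\log r}{\log p}\,k-O(\log k).$$
*In particular, $m_2(2^k)/k\to\log4/\log3=1.2618\ldots$*

(b) *Let $t$ be the least power of $2$ exceeding $m$. Let $N^\dagger(m)$ be the largest multiple $N$ of $t$ with $m_2(N)<m$. Put $\beta=2$ if $t=m+1$, and $\beta=\sqrt3$ otherwise. As $m\to\infty$,*
$$(1-o(1))\,\beta^m\le N^\dagger(m)\le m^{O(1)}\beta^m .$$

The upper bound in Theorem 2 is a routine extension of the arguments in [5, 13]. The new content is the matching existence results.

### Method

Kuperberg, Lovett and Peled (KLP) [11] gave a criterion for a finite set to have a subset with the correct averages on a space $L$ of functions. Its main hypotheses are symmetry, divisibility, and a short integer basis of $L^\perp$. Weiß [14] used it to obtain $t$-designs in polar spaces, producing the short basis by local decoding.

We follow this plan. Each class of a partition of order $m$ is a design for the space $L$ of polynomials of degree less than $m$ on $[N]$. Here $L^\perp$ consists of the multiples of $(x-1)^m$. Two obstacles prevent a direct application.

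First, there is no transitive symmetry group, and the polynomial losses in the KLP theorem would destroy the sharp constants. Section 3 proves a substitute by absorption. It needs only translations and reflection, and it loses only powers of $\log N$.

Second, $L^\perp$ has no short integer basis. Some basis element must be nonzero at $-1$, and then its $\ell_1$-norm is at least $2^m$. We therefore *add* constraints, replacing $(x-1)^m$ by a product $G$ of cyclotomic polynomials. Section 4 starts with many extra factors and uses local decoders to remove all that can be removed cheaply. Section 5 shows that the remaining factors satisfy the divisibility condition.

Besides the prime number theorem, Mertens's estimate and Minkowski's convex body theorem, we use two classical facts. Here $\Phi_n$ is the $n$th cyclotomic polynomial.

* **Sunflower lemma** [8]. Among more than $s!(r-1)^s$ distinct sets of size $s$, there are $r$ whose pairwise intersections all coincide.
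* **Cyclotomic resultants** [1]. For $a>b\ge1$, the quantity $\log|\mathrm{Res}(\Phi_a,\Phi_b)|$ equals $\varphi(b)\Lambda(a/b)$ if $b\mid a$, and $0$ otherwise.

**Notation.** We identify $\mathbb R^N$ and $\mathbb Z^N$ with the real and integer polynomials of degree less than $N$. Norms are norms of coefficient vectors. A set $A\subseteq[N]$ is identified with $\sum_{a\in A}x^a$, and we put $U=1+x+\dots+x^{N-1}$.

When no modulus is shown, $f\equiv g$ means $(x-1)^m\mid f-g$. Two sets are congruent exactly when their power sums of degrees $0,\dots,m-1$ agree.

## 2. The upper bound

**Lemma 4.** *If $r\mid N$, then $m_r(N)\le B(N)$.*

*Proof.* Let $A_1,\dots,A_r$ be a partition of order $m$. For $1\le i\le m$, the number $\binom Ni=\sum_{a<N}\binom a{i-1}$ is divisible by $r$. Let $p\mid r$ be prime and put $b=v_p(N/r)+1$. Since $p^b\mid N$, we have
$$v_p\binom N{p^b}=v_p(N)-b=v_p(r)-1.$$
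Hence $m<p^b$. This proves $m\le D(N)$.

Now let $q\nmid N$ be a power of any prime $p$, and let $\zeta$ be a primitive $q$th root of unity. If all the values $A_i(\zeta)$ were equal, then
$$r(1-\zeta)A_1(\zeta)=1-\zeta^N\ne0.$$
Taking norms would give $r^{\varphi(q)}p\le2^{\varphi(q)}$, which is false.

So some $P=A_i-A_j$ has $P(\zeta)\neq0$. This number is divisible by $(1-\zeta)^m$, and its conjugates have modulus at most $N$. Taking norms gives $p^m\le N^{\varphi(q)}$. Thus $m\le\kappa(N)\log N$. ∎

For every prime power $q$,

$$\frac{\varphi(q)}{\Lambda(q)}\ge\frac{q-1}{\log q}>1.\tag{1}$$

The first inequality is an equality for primes, and the middle expression increases with $q$. By the prime number theorem, some prime of size at most $(1+o(1))\log N$ does not divide $N$. Hence

$$B(N)\le(1+o(1))\frac{(\log N)^2}{\log\log N}.\tag{2}$$

## 3. An existence criterion

In Sections 3–5, $N$ is sufficiently large in terms of $r$, and $1\le m\le(\log N)^2$. Put

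$$s=\lceil2(\log N)^5\rceil,\qquad K=2rs^2 .$$

A *relation* is a polynomial $f\in\mathbb Z^N$ with $f\equiv0$. A *block* is an $r$-tuple of disjoint nonempty subsets of $[N]$, called its *parts*, that are congruent to each other. Its *support* is the union of its parts. Translates and reflections of blocks are blocks, provided they stay in $[N]$.

**Lemma 5.** *Every $K$-element subset of $[N]$ contains the support of a block.*

*Proof.* The set has $\binom Ks\ge(2rs)^s$ subsets of size $s$. Their vectors of power sums of degrees less than $m$ take at most $N^{m^2}\le2^s$ values. So at least $(rs)^s>s!(r-1)^s$ of these subsets are congruent to each other. Choose a sunflower of $r$ of them and delete its common intersection. ∎

The next lemma is the analogue of local correctability in [11], where pigeonhole is combined with a transitive group.

**Lemma 6.** *Let $n\in[N]$ and $Z\subseteq[N]\setminus\{n\}$, with $K(|Z|+1)\le N/2$. Then there is a block whose support has at most $K$ elements, contains $n$, and avoids $Z$.*

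*Proof.* After a reflection we may assume $n\le(N-1)/2$. Let
$$S=\{0\}\cup\{z-n:z\in Z,\ z>n\}.$$
For $i=1,\dots,K$, let $t_i$ be the least nonnegative integer outside $\bigcup_{h<i}(t_h+S)$. Then
$$t_1<\dots<t_K\le(K-1)|S|<N/2,$$
and $t_i-t_h\notin S$ for $h<i$.

By Lemma 5, some block is supported in $\{t_1,\dots,t_K\}$. Translate it so that its least element is $n$. Its other elements have the form $n+t_i-t_h$ with $h<i$, so they lie in $[N]\setminus Z$. ∎

Fix a maximal set $J\subseteq[N]$ that supports no nonzero relation with coefficients in $\{0,\pm1\}$. Lemma 5 gives $|J|<K$. By maximality, each monomial $x^n$ with $n\in[N]$ is congruent to a polynomial $\pi(x^n)$ supported on $J$ with coefficients in $\{0,\pm1\}$.

Extend $\pi$ linearly to $\mathbb R^N$. Then $\pi f\equiv f$ for all $f$, and

$$\|f\|_*:=\|\pi f\|_\infty\le\|f\|_1$$

defines a seminorm. For a subgroup $\Gamma\le\mathbb Z^N$ with real span $\mathbb R\Gamma$, define the covering radius

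$$\rho(\Gamma)=\sup_{f\in\mathbb R\Gamma}\ \min_{g\in\Gamma}\|f-g\|_* .$$

The minimum exists because $\pi\Gamma\subseteq\mathbb Z^J$ is discrete. The triangle inequality gives $\rho(\Gamma+\Gamma')\le\rho(\Gamma)+\rho(\Gamma')$.

If $\mathbb R\Gamma$ is spanned by elements of $\Gamma$ of $\ell_1$-norm at most $K$, then

$$\rho(\Gamma)\le K^2.\tag{3}$$

Indeed, the images of fewer than $K$ of these elements form a basis of $\pi(\mathbb R\Gamma)$. Expand $\pi f$ in this basis and round the coefficients to integers.

**Proposition 7.** *Let $\Gamma$ be a group of relations such that*

$$U\in\Gamma+r\mathbb Z^N\qquad\text{and}\qquad\rho(\Gamma)\le N/K^4.$$

*Then $m_r(N)\ge m$.*

*Proof.* Let $\Gamma_1$ be generated by $\Gamma$ together with all relations of $\ell_1$-norm at most $K$. By (3), $\rho(\Gamma_1)\le N/K^4+K^2$. Put
$$H=\lceil N/K^4+K^2+K\rceil\le 2N/K^4.$$
All blocks below have supports of size at most $K$.

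*Step 1: reserve absorbers.* For each $j\in J$, choose $r^2H$ blocks containing $j$, and *puncture* each of them by deleting $j$. We can do this so that all the punctured supports, over all $j$, are pairwise disjoint. To see this, choose the blocks one at a time by Lemma 6, with $Z$ the set of points already used, other than $j$. The lemma applies because
$$K(|Z|+1)\le r^2HK^3\le2r^2N/K\le N/2.$$

*Step 2: cover almost everything.* Use Lemma 5 repeatedly to remove disjoint blocks from the rest of $[N]$, until a set $F$ with $|F|<K$ remains. Then

$$U=F+\sum_{\text{blocks}}(\text{support})-r^2H\sum_{j\in J}x^j,$$

where the sum runs over the blocks of both steps, before puncturing.

The support of a block $(A_1,\dots,A_r)$ equals $rA_1+\sum_i(A_i-A_1)$, which lies in $r\mathbb Z^N+\Gamma_1$. Hence $F=ry+w$ for some $y\in\mathbb Z^N$ and $w\in\Gamma_1$.

Choose $w'\in\Gamma_1$ with $\|w/r-w'\|_*\le\rho(\Gamma_1)$, and put
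$$z=\pi(y+w')=\sum_{j\in J}z_jx^j.$$
The $z_j$ are integers. Since $y+w'=F/r-(w/r-w')$, we have
$$|z_j|\le H\qquad\text{and}\qquad rz\equiv F.$$

*Step 3: absorb the remainder.* Put $F$ into class $1$. For every block, punctured or not, put its $r$ parts into $r$ different classes. Among the $r^2H$ blocks punctured at $j$, send the part that lost $j$

* to class $1$ exactly $rH+(r-1)z_j$ times;
* to each class $i\ge2$ exactly $rH-z_j$ times.

These numbers are nonnegative and sum to $r^2H$. We obtain a partition of $[N]$.

Let $S$ be the sum of the first parts of all the blocks before puncturing, and put $S'=S-rH\sum_{j\in J}x^j$. Each class $i\ge2$ is congruent to $S'+z$. Class $1$ is congruent to $S'+F-(r-1)z\equiv S'+z$. So the partition has order $m$. ∎

## 4. Choosing the extra constraints

Call a polynomial $G$ *admissible* if
$$G=\prod_{n<K}\Phi_n^{e_n},\qquad e_1\ge m,\qquad \deg G<K.$$
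Let $\Gamma_G$ be the group of multiples of $G$ in $\mathbb Z^N$, and write $\rho(G)=\rho(\Gamma_G)$. Then $\Gamma_G$ is a group of relations, and $\mathbb R\Gamma_G$ consists of all multiples of $G$ in $\mathbb R^N$.

**Lemma 8.** *There is an admissible $G_0$ with $\rho(G_0)\le K^2$.*

*Proof.* Lemma 5 gives a nonzero relation $P$ with coefficients in $\{0,\pm1\}$ and degree less than $K$. Dividing by a power of $x$, we may assume $P(0)\ne0$. For $1\le k\le K$, the polynomial $P_k=P(x^k)$ is a relation of $\ell_1$-norm at most $K$. Let $G_0$ be the monic greatest common divisor of $P_1,\dots,P_K$.

If $G_0(\xi)=0$, then $\xi\ne0$, and $\xi,\xi^2,\dots,\xi^K$ are all roots of $P$. Two of them coincide, so $\xi$ is a root of unity of order less than $K$. Since $G_0$ has rational coefficients, divides $P$, and is divisible by $(x-1)^m$, it is admissible.

Any $f\in\mathbb R\Gamma_{G_0}$ can be written as $\sum_k a_kP_k$ with $a_k\in\mathbb R[x]$. Reducing $a_2,\dots,a_K$ modulo $P_1$ and adjusting $a_1$, we may assume $\deg(a_kP_k)<K+K^2\le N$ for $k\ge2$. Then $\deg(a_1P_1)<N$ as well. So $\mathbb R\Gamma_{G_0}$ is spanned by the polynomials $x^iP_k$ of degree less than $N$, and (3) applies. ∎

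Put

$$T=\lfloor N/K^8\rfloor,\qquad\lambda=\log(T/2)=\log N-O(\log\log N).$$

The next lemma bounds the cost of removing one cyclotomic factor.

**Lemma 9.** *Suppose that $G$ and $G\Phi_n$ are admissible, and that $\Phi_n$ has multiplicity $e\ge0$ in $G$. Let $\Omega$ be the set of primitive $n$th roots of unity. Put $\gamma_\omega=G^{(e)}(\omega)/e!$ and $R=\prod_{\omega\in\Omega}|\gamma_\omega|$. Then*

$$\rho(G)\le\rho(G\Phi_n)+K^3\,(2/T)^e\,R^{1/\varphi(n)} .$$

*Proof.* Write $d=\varphi(n)<K$. Each $\gamma_\omega$ is nonzero.

*Step 1: decoders.* Let $u_k(x)=(1+x+\dots+x^{k-1})/k$. For $\omega\in\Omega$ define

$$Q_\omega(x)=\Big(\frac\omega T\Big)^e\big((x/\omega)^T-1\big)^e\prod_{\xi}u_{\operatorname{ord}(\xi/\omega)}(x/\omega).$$

Here $\xi$ runs, with multiplicity, over the roots of $G\Phi_n$ other than $\omega$, and $\operatorname{ord}$ denotes multiplicative order.

The factor indexed by $\xi$ vanishes at $\xi$ and equals $1$ at $\omega$. It has $\ell_1$-norm $1$ and degree less than $K^2$. Therefore

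$$\|Q_\omega\|_1\le(2/T)^e,\qquad\deg Q_\omega\le KT+K^3<N.$$

The Taylor expansion of $Q_\omega$ at $\omega$ begins with $(x-\omega)^e$. It follows that $Q_\omega/G$ is a polynomial, that it equals $1/\gamma_\omega$ at $\omega$, and that it vanishes on $\Omega\setminus\{\omega\}$. The coefficients of $Q_{\bar\omega}$ are the complex conjugates of those of $Q_\omega$.

*Step 2: rounding.* Consider the $d$-dimensional real Euclidean space
$$W=\{c\in\mathbb C^\Omega:c_{\bar\omega}=\overline{c_\omega}\text{ for all }\omega\}.$$
The vectors $(\gamma_\omega g(\omega))_\omega$ with $g\in\mathbb Z[x]$ form a lattice in $W$. Each arises from a unique $g$ of degree less than $d$. By Hadamard's inequality, the covolume is
$$\big|\det(\gamma_\omega\omega^i)_{\omega\in\Omega,\ 0\le i<d}\big|\le R\,d^{d/2}.$$

Minkowski's theorem, applied to a cube, gives a nonzero lattice vector $(a_\omega)$ of length at most $dR^{1/d}$. All its coordinates are nonzero because $\Phi_n$ is irreducible. So the lattice vectors $(\omega^ia_\omega)_\omega$, for $0\le i<d$, are linearly independent and have the same length. Hence every point of $W$ lies within distance $d^2R^{1/d}$ of the lattice.

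*Step 3: conclusion.* Let $f=Gh\in\mathbb R\Gamma_G$. By Step 2 there is $g\in\mathbb Z[x]$ of degree less than $d$ such that the numbers
$$c_\omega=\gamma_\omega\big(h(\omega)-g(\omega)\big)$$
satisfy $|c_\omega|\le d^2R^{1/d}$. The polynomial $Q=\sum_\omega c_\omega Q_\omega$ is real, and
$$\|Q\|_*\le\|Q\|_1\le d^3(2/T)^eR^{1/d}.$$

By Step 1, $(f-Gg-Q)/G$ is a polynomial vanishing on $\Omega$. Thus $f-Gg-Q\in\mathbb R\Gamma_{G\Phi_n}$, and it lies within $\|\cdot\|_*$-distance $\rho(G\Phi_n)$ of $\Gamma_{G\Phi_n}\subseteq\Gamma_G$. Since $Gg\in\Gamma_G$, the lemma follows. ∎

**Proposition 10.** *There is an absolute constant $C_0$ with the following property. Put*
$$\mu=m/\lambda,\qquad E=C_0\,\mu\log^2(2+\mu).$$
*Then there is an admissible $G=\prod_n\Phi_n^{e_n}$ with $e_1=m$ and $\rho(G)\le N/K^4$, such that the degrees $d_n=e_n\varphi(n)$ satisfy*

$$\lambda d_n\le m\Lambda(n)+E\qquad(n\ge2),\tag{4}$$

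$$\sum_{j\ge0,\ np^j\ge2}d_{np^j}\le E\qquad(n\ge1,\ p\text{ prime}).\tag{5}$$

*Proof.* Start from $G_0$. Pass from an admissible $G\Phi_n$ to an admissible $G$ whenever, in the notation of Lemma 9,
$$\log R\le\lambda(e+1)\varphi(n).$$
Each step increases $\rho$ by at most $K^3T/2$, and there are fewer than $K$ steps. So the process ends at an admissible $G=\prod\Phi_n^{e_n}$ with
$$\rho(G)\le K^2+K^4T/2\le N/K^4.$$

Suppose that $G/\Phi_n$ is admissible. This means that either $n\ge2$ and $e_n\ge1$, or $n=1$ and $e_1>m$. Since the process has stopped,

$$\lambda d_n<(e_n-1)\sum_{\Phi_n(\omega)=0}\log|\Phi_n'(\omega)|+\sum_{k\ne n}e_k\log|\mathrm{Res}(\Phi_n,\Phi_k)|.$$

The algebraic integer $\Phi_n'(\omega)$ divides $n\omega^{n-1}$, so $\prod_\omega|\Phi_n'(\omega)|\le n^{\varphi(n)}$. The resultant formula and the inequality $\varphi(nk)\ge\varphi(n)\varphi(k)$ now give

$$\lambda d_n<d_n\log n+\sum_{k\mid n}\Lambda(k)\,d_{n/k}+\sum_{k\ge2}\frac{\Lambda(k)}{\varphi(k)}\,d_{nk}.\tag{6}$$

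We apply a maximum principle to (6). Put
$$\Delta=\max_{n\ge2}d_n,\qquad y=\max\big(\{2\}\cup\{n:e_n>0\}\big)\le K.$$
We have $\sum_{k\mid n}\Lambda(k)=\log n$ and $\sum_{k\le y}\Lambda(k)/\varphi(k)\le2\sum_{k\le y}\Lambda(k)/k\ll\log y$. Separating the term $k=n$ from the first sum in (6), we obtain

$$\lambda d_n\le e_1\Lambda(n)+C\Delta\log y\qquad(n\ge2),\tag{7}$$

with $C$ absolute. This holds trivially when $e_n=0$.

For large $N$ we have $C\log y\le C\log K\le\lambda/2$. If $\Delta>0$, apply (7) to an $n\le y$ with $d_n=\Delta$. In all cases,

$$\Delta\le\frac{2e_1\log y}{\lambda}.\tag{8}$$

If $e_1>m$, then (6) also holds for $n=1$, and it gives
$$\lambda e_1<C\Delta\log y\le2Ce_1(\log K)^2/\lambda.$$
This is impossible for large $N$. Hence $e_1=m$, and (8) becomes $\Delta\le2\mu\log y$.

If $y>2$, then $e_y\ge1$, so
$$\sqrt{y/2}\le\varphi(y)\le\Delta\le2\mu\log y.$$
Thus $\log y\ll\log(2+\mu)$, and this also holds when $y=2$. Consequently $\Delta\log y\ll\mu\log^2(2+\mu)$.

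For a suitable $C_0$, (4) now follows from (7). The sum in (5) has $O(\log y)$ nonzero terms, each at most $\Delta$, so (5) follows too. ∎

## 5. Divisibility

**Lemma 11.** *Let $r\mid N$, let $G=\prod\Phi_n^{e_n}$ be admissible, and put $d_n=e_n\varphi(n)$. Suppose that*

1. *every $n$ with $e_n>0$ divides $N$;*
2. *$\sum_{j\ge0}d_{np^j}\le D(N)$ for every prime $p\mid r$ and every $n$ coprime to $p$.*

*Then $U\in\Gamma_G+r\mathbb Z^N$.*

*Proof.* Let $p\mid r$ be prime and put $a=v_p(r)$. Write $M=N/p^{a-1}=p^bM'$ with $p\nmid M'$. Then $b=v_p(N/r)+1$, so $p^b\ge D(N)+1$.

In $\mathbb F_p[x]$ we have $\Phi_{np^j}=\Phi_n^{\varphi(p^j)}$ whenever $p\nmid n$. By the two hypotheses,
$$(x-1)G=\prod_{n\mid M'}\Phi_n^{f_n}\quad\text{in }\mathbb F_p[x],\qquad\text{with } f_n\le1+D(N)\le p^b.$$
This divides $\prod_{n\mid M'}\Phi_n^{p^b}=x^M-1$ in $\mathbb F_p[x]$.

So $x^M\in1+p\mathcal R$ in the ring $\mathcal R=\mathbb Z[x]/((x-1)G)$. For $i\ge1$, the $p$th power of an element of $1+p^i\mathcal R$ lies in $1+p^{i+1}\mathcal R$. Hence $x^N\in1+p^a\mathcal R$. This holds for every $p\mid r$, so $x^N-1\in r\mathcal R$.

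Divide with remainder in $\mathbb Z[x]$ to get $U=Gh+g$ with $\deg g<\deg G$. Then $(x-1)g$ is the remainder of $x^N-1$ on division by $(x-1)G$, so its coefficients are divisible by $r$. The same is therefore true of $g$. Finally, $Gh\in\Gamma_G$. ∎

**Proposition 12.** *Let $r\mid N$, and let $E$ be as in Proposition 10. If*

$$m+2E<\min\{\kappa(N)\lambda,\ D(N)+1\},$$

*then $m_r(N)\ge m$.*

*Proof.* Take $G$ from Proposition 10. We check the hypotheses of Lemma 11.

Suppose that $e_n>0$ and $n\nmid N$. Choose a prime power $q\mid n$ with $q\nmid N$. Then $\varphi(q)\le\varphi(n)$ and $\Lambda(n)\le\Lambda(q)$. Since $\Lambda(q)>1/2$, inequality (4) gives
$$\lambda\varphi(q)\le\lambda d_n\le m\Lambda(q)+E\le(m+2E)\Lambda(q)<\kappa(N)\lambda\Lambda(q).$$
This contradicts the definition of $\kappa(N)$. So hypothesis 1 holds.

By (5), each sum in hypothesis 2 is an integer that is at most $m+E<D(N)+1$. So hypothesis 2 holds.

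Lemma 11 and Proposition 7, applied to $\Gamma=\Gamma_G$, finish the proof. ∎

## 6. Proofs of the theorems

### Proof of Theorem 2

The upper bound is Lemma 4. For the lower bound, put $\eta=C_1(\log\log N)^2/\log N$. If the constant $C_1$ is large enough, then

$$\lambda\ge(1-\eta)\log N+1,\qquad\text{and}\qquad E\le\eta m\ \text{ for all }1\le m\le(\log N)^2.$$

Write $B=B(N)\ge1$ and take $m=\lceil(1-5\eta)B\rceil$. For large $N$ we have $1\le m\le2B$, and $m\le(\log N)^2$ by (2). Then
$$m+2E<(1-5\eta)B+1+4\eta B=(1-\eta)B+1.$$
The right side is at most $D(N)+1$. Since $\kappa(N)>1$, it is also at most
$$\kappa(N)\big((1-\eta)\log N+1\big)\le\kappa(N)\lambda.$$
Proposition 12 gives $m_r(N)\ge m\ge(1-5\eta)B$. ∎

### Proof of Theorem 1

Lemma 4 and (2) give $m_r(N)\le(1+o(1))(\log N)^2/\log\log N$. (If $r\nmid N$, then $m_r(N)=0$.) This is the required upper bound on the maximum. Inverting it gives
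$$\log N_r(m)\ge(1-o(1))\sqrt{\tfrac12m\log m}.$$

For the converse, let $y$ be a large integer and put
$$N=r^{1+\lceil2\log_2y\rceil}\operatorname{lcm}(1,\dots,y).$$
The prime number theorem gives $\log N\sim y$, and clearly $D(N)\ge y^2$. Every prime power not dividing $N$ exceeds $y$, so $\kappa(N)\ge(y-1)/\log y$ by (1). Theorem 2 gives
$$m_r(N)\ge(1-o(1))\,\frac{y^2}{\log y}.$$

Fix $0<\varepsilon<1$. The choice $y=\lceil(1+\varepsilon)\sqrt{\frac12m\log m}\,\rceil$ gives $m_r(N)\ge m$ for large $m$. The choice $y=\lfloor(1-\varepsilon)\log X\rfloor$ gives $N\le X$ for large $X$. Letting $\varepsilon\to0$ proves both asymptotic formulas. ∎

### Proof of Theorem 3(a)

Let $N=r^k$ with $k$ large. Then $p$ is the least prime power not dividing $N$. By (1), $\kappa(N)$ equals the constant $\kappa=(p-1)/\log p$. Lemma 4 gives $m_r(N)\le\kappa\log N$.

Also $D(N)\ge2^k-1$, and $E=O(1)$ uniformly for $m\le\kappa\lambda$. So Proposition 12 applies to some
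$$m=\kappa\lambda-O(1)=\kappa k\log r-O(\log k).\qquad∎$$

### Proof of Theorem 3(b)

Here $r=2$, so $D(N)=2^{v_2(N)}-1$. Note that $t\le2m$.

*Lower bound.* If $t\mid N$, $3\nmid N$ and $N<3^{m/2}$, then $m_2(N)<m$ by Lemma 4. There is such an $N$ within $O(m)$ of $3^{m/2}$.

Now suppose that $t=m+1$. We use an observation of Berend and Golan [2]. Let $N$ be an odd multiple of $t$, and let $P$ be a Littlewood polynomial of length $N$ divisible by $(x-1)^m$. Modulo $2$ we have $P=U$, in which $x-1$ has multiplicity exactly $t-1=m$. So $(x+1)(x-1)^m$ cannot divide $P$, and hence $P(-1)\ne0$. Since $2^m\mid P(-1)$, we get $N\ge2^m$. Thus $N^\dagger(m)\ge2^m-O(m)$.

*Upper bound.* Let $t\mid N$ and $N\ge m^A\beta^m$, where $A$ is a large constant and $m$ is large. Then $m\le2\log N$, so $E=O(1)$. Since $\lambda\ge\log N-O(\log\log N)$, a suitable choice of $A$ ensures that
$$\lambda>m\log\beta+E.$$

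Take $G$ from Proposition 10. For $n\ge3$, (1) gives $\Lambda(n)/\varphi(n)\le\frac12\log3\le\log\beta$. So (4) forces $e_n=0$. For $n=2$, (4) gives $\lambda e_2\le m\log2+E$. There are two cases.

* If $t=m+1$, then $\beta=2$, so $e_2=0$.
* If $t\ge m+2$, then $\lambda e_2<2\lambda$, so $e_2\le1$.

In both cases $G=(x-1)^m(x+1)^{e_2}$ with $m+e_2\le t-1\le D(N)$. Lemma 11 and Proposition 7 give $m_2(N)\ge m$. ∎
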